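\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{nThm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title{Einstein deformations of hyperbolic cone-manifolds\\ with cone angles at most $2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed hyperbolic cone-manifold of dimension $n\ge3$ whose singular locus is a submanifold of codimension $2$ and whose cone angles are at most $2\pi$. We prove that every nearby choice of angles is realized by an Einstein cone metric, which depends analytically on the angles and is locally unique up to isometry. This extends the local rigidity theorem of Hodgson and Kerckhoff to all dimensions. It also integrates the infinitesimal deformations that Montcouquiol constructed for angles smaller than $\pi$. No symmetry and no lower bound on the tube radius are assumed.
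\end{abstract}

\bigskip

A closed hyperbolic manifold of dimension at least $3$ has no Einstein deformations \cite{Koi}. Cone singularities restore a finite amount of freedom. Hodgson and Kerckhoff \cite{HK} proved that hyperbolic $3$-cone-manifolds, singular along a link and with angles at most $2\pi$, are locally parametrized by their cone angles.

Montcouquiol \cite{Mon} proposed that this should remain true in higher dimensions if hyperbolic metrics are replaced by Einstein metrics. He proved infinitesimal rigidity relative to the angles when these are smaller than $2\pi$. When they are smaller than $\pi$, he realized each variation of the angles by an infinitesimal Einstein deformation. He asked whether these deformations can be integrated, at least for small angles.

Later results cover other situations. In dimension $3$ the singular locus may have vertices \cite{MM,Mon2,Wei}. For K\"ahler--Einstein metrics there is a complete theory of varying the angle, based on a scalar equation \cite{Don,JMR}. Gluing produces Einstein metrics from hyperbolic ones when there is a very wide tube or a long filling curve \cite{And,Bam,FP,HJ}. Most recently, cone angles have been varied on $4$-manifolds with a torus action \cite{Ozu,BL,LS}. There the symmetry removes the dependence along the singular locus, and with it the main analytic difficulty; see \cite[\S1]{Ozu}, and \cite{Maz2} for background. To our knowledge, Montcouquiol's question has remained open for $n\geq4$.

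We answer it on the whole range of Hodgson and Kerckhoff, including the endpoint $2\pi$, and we prove local uniqueness.

\section{Presentation of the results}

Let $M$ be a closed connected manifold of dimension $n\geq3$, let $\Sigma=\coprod_{i=1}^p\Sigma_i$ be a closed submanifold of codimension $2$, and put $M^\circ=M\setminus\Sigma$. A metric $G$ on $M^\circ$ is a \emph{cone metric with angles} $\alpha'=(\alpha'_i)$ if, in suitable cylindrical coordinates near each $\Sigma_i$,
\begin{equation}\label{cone}
G=dr^2+\Big(\frac{\alpha_i'}{2\pi}\Big)^2r^2(d\theta+\omega)^2+\hat g+q,\qquad |q|+r|\n q|=O(r^{\kappa}).
\end{equation}
Here $\omega$ and $\hat g$ are a $1$-form and a metric on $\Sigma_i$, and $\kappa=\min(1+\mu,2\pi/\alpha'_i)$ for some $\mu>0$. For $\alpha_i'<2\pi$ this is the definition of \cite{Mon}, except that the normal connection may have curvature.

Throughout, $g$ is a hyperbolic cone metric on $(M,\Sigma)$ with angles $\alpha\in(0,2\pi]^p$.

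\begin{nThm}[\ref{exist}]
There is a family of cone metrics $g_{\alpha'}$ with angles $\alpha'$, defined and real-analytic for $\alpha'$ in a neighbourhood of $\alpha$ in $\mathbb R^p$, such that
\[g_\alpha=g,\qquad \Ric(g_{\alpha'})=-(n-1)g_{\alpha'}.\]
\end{nThm}

\begin{nThm}[\ref{rigid}]
There is a neighbourhood of $g$, in the space of cone metrics of \S\ref{spaces}, in which every metric $G$ with angles $\alpha'$ and $\Ric(G)=-(n-1)G$ is isometric to $g_{\alpha'}$. The isometry is isotopic to the identity and preserves each $\Sigma_i$ with $\alpha'_i\neq2\pi$.
\end{nThm}

The metrics can be given any prescribed finite differentiability on $M^\circ$ and along $\Sigma$. The neighbourhoods may depend on this choice.

Differentiating the family realizes every variation of the angles by an infinitesimal Einstein deformation. So already at the linear level the bound $\pi$ of \cite{Mon} is replaced by $2\pi$. The endpoint has a consequence for smooth manifolds: \emph{if $\Sigma$ is any closed embedded totally geodesic submanifold of codimension $2$ in a closed hyperbolic manifold, then all angles close to $2\pi$, on either side, are realized by Einstein cone metrics along $\Sigma$.} The hypothesis on the angles cannot be dropped from the linear theory, since there are infinitesimally flexible examples in dimension $3$ with angles larger than $2\pi$ \cite{Izm}.

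\medskip

We start from three tools used in \cite{Mon}: the Bianchi gauge, Koiso's Weitzenb\"ock formula and separation of variables. When an angle exceeds $\pi$, the solutions of the linearized equation in Bianchi gauge are in general unbounded, so they cannot be fed into the nonlinear equation. We therefore use the gauge only to find a weak solution (Section \ref{weak}). We then show that its singular terms are trivial deformations, and remove them without losing derivatives (Section \ref{linear}). This gives a surjectivity statement for the ungauged operator, which is enough for the implicit function theorem (Section \ref{nonlinear}).

At the angle $2\pi$ one more term appears, the second fundamental form of $\Sigma$. It can be continued to nearby angles only if it is trace-free, a fact known formally in physics \cite{LM}. We remove its trace by moving $\Sigma$, which amounts to inverting the Jacobi operator.

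\section{Preliminaries}

\subsection{Cone-manifolds}

Put $m=n-2$ and $\gamma_i=2\pi/\alpha_i\geq1$. We drop the index $i$ when working near one component. On a tube $U=\{0<r<a\}$ with $a\le1$,
\[g=dr^2+\gamma^{-2}\sinh^2r\,d\theta^2+\cosh^2r\,g_\Sigma,\qquad\theta\in\mathbb R/2\pi\mathbb Z .\]
Here $U=(0,a)\times\cN$, where $\cN\to\Sigma$ is a flat circle bundle. If $\cN$ is not orientable, we work on a double cover of $U$ and average at the end. We extend $r$ to a smooth positive function on $M^\circ$.

We use the orthonormal coframe $e^r=dr$, $e^\theta=\gamma^{-1}\sinh r\,d\theta$, $e^1,\dots,e^m$, where the $e^j/\cosh r$ form an orthonormal coframe of $\Sigma$. Through its components, a tensor on $U$ becomes a function of $r$ with values in the sections of a fixed bundle over $\cN$. The operators $\p_r$, $\p_\theta$ and the horizontal covariant derivative $\n^\Sigma$ act on these components, and
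\begin{equation}\label{conn}
\n_{e_r}=\p_r,\qquad\n_{e_\theta}=\frac{\gamma\p_\theta+\cosh r\,J}{\sinh r},\qquad\n_{e_j}=\frac{\n^\Sigma_j+\sinh r\,\Gamma_j}{\cosh r}.
\end{equation}
Here $J$ and $\Gamma_j$ are the infinitesimal rotations with $Je^r=e^\theta$, $Je^\theta=-e^r$ and $\Gamma_je^r=e^j$, $\Gamma_je^j=-e^r$. Write $J=iS$ and call the eigenvalues of $S$ \emph{spins}. The form $\e=e^r+ie^\theta$ has spin $-1$. A tensor is \emph{tangential} if it involves only the $e^j$. The symmetric $2$-tensors of spin $0$ are the sums of a tangential tensor and a multiple of $g_C=\e\odot\bar\e=(e^r)^2+(e^\theta)^2$.

\subsection{The linearized Einstein equation}

Put $E(G)=\Ric(G)+(n-1)G$. Let $\delta^*$ be the symmetrized covariant derivative, $\delta$ its adjoint, and $\bar h=h-\frac12(\tr h)g$. The Bianchi operator is $Bh=\delta\bar h$, with formal adjoint $B^tX=\overline{\delta^*X}$. At the hyperbolic metric $g$ we have the standard identities (\cite[Chapters 1 and 12]{Bes}, \cite{Mon})
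\begin{gather}
2E'=P-2\delta^*B,\qquad L:=2B\delta^*=\n^*\n+(n-1),\qquad E'\delta^*=0,\qquad PB^t=B^tL,\label{ident}\\
P=\n^*\n-2+2g\tr=\delta^\n d^\n+\n\delta+(n-2)+g\tr.\label{koiso}
\end{gather}
In \eqref{koiso}, $2$-tensors are viewed as $1$-forms with values in $T^*M$.

\subsection{Generalized Fourier decomposition}

Let $\Omega$ be the Lichnerowicz Laplacian of $\Sigma$, computed with $\n^\Sigma$ and acting on components. It differs from $(\n^\Sigma)^*\n^\Sigma$ by a parallel endomorphism. Locally it is the Casimir operator of the isometry group of $\mathbb H^m$, so it commutes with $\n$, $\p_r$, $\p_\theta$, $J$ and contractions. Put $\Lambda=(\Omega+c_0)^{1/2}$, with $c_0$ fixed so that $\Lambda\geq1$ on all the tensor bundles used below.

A \emph{block} is a joint eigenspace $\p_\theta=ik$, $\Lambda=\lambda$. Blocks are finite-dimensional and decompose $L^2(\cN)$ orthogonally. Our operators preserve the pair $(k,\lambda)$, and $\n^\Sigma=O(\lambda)$ on a block. We write $|c|$ for the $L^2(\cN)$ norm of an element of a block, and set
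\[t=k\gamma,\qquad\rho=\lambda r.\]
By conjugation we may take $t\ge0$. Then either $t=0$ or $t\geq1$. This is where the hypothesis on the angles enters. For fixed $t$ and $\rho\leq2$, \eqref{conn} gives
\begin{equation}\label{flat}
\n=\n_0+\sum_je^j\otimes\n^\Sigma_j+O(r),\qquad
\n_0=\frac\e2\otimes\Big(\p_r+\frac{t+S}r\Big)+\frac{\bar\e}2\otimes\Big(\p_r-\frac{t+S}r\Big),
\end{equation}
where $O(r)$ contains no $r$-derivative and is uniform in $\lambda$.

Fix $\mu\in(0,\frac14)$ so small that
\begin{equation}\label{mu}
\text{no number }k\gamma_i+j\ \ (k,j\in\mathbb Z,\ |j|\le2)\text{ lies in }(-1,\mu-1]\cup(1,1+\mu].
\end{equation}
In particular $t>1$ implies $t>1+\mu$. One further smallness condition on $\mu$ appears in Lemma \ref{Llem}.

\subsection{Deformations of cone-manifolds}\label{spaces}

Fix an integer $s>\frac n2+4$. Let $\bH^s$ be the Sobolev space on $M^\circ$ defined near $\Sigma$ by $s$ derivatives $r\p_r,\p_\theta,\n^\Sigma$ of the components in $L^2(\frac{dr}r\,d\theta\,dv_\Sigma)$. Let $\cA$ be the uniformly local version of $\bH^s$ on the cylinder with coordinate $\log r$. It is a Banach algebra, it acts on each $r^\sigma\bH^s$, and $\bH^s\subset\cA\subset r^{-\sigma}\bH^s$ for $\sigma>0$. Put $\cY=r^{\mu-1}\bH^s$. With $\|\cdot\|$ the $L^2$ norm of $g$, we have on a block
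\[\|u\|_\cY\simeq\sum_{j\le s}(\lambda+|k|)^{s-j}\|r^{-\mu}(r\p_r)^ju\|.\]

Let $\cX_0$ be the Hilbert space of symmetric $2$-tensors $h$ such that
\[h,\ \n h,\ \n^2h\in\cY,\qquad\text{and, on the tubes,}\qquad r^{-2}\p_\theta h,\ r^{-1}\n\p_\theta h\in\cY.\]
It contains the smooth $\theta$-invariant tensors on $M$, and the tensors which are $O(r^{1+\mu'})$, $\mu'>\mu$, together with $s+2$ derivatives $r\p_r,\p_\theta,\n^\Sigma$. Integrating in $r$ and then using \eqref{conn}, we get
\begin{equation}\label{alg}
h,\ \n h\in\cA,\qquad Jh\in r\cA\qquad(h\in\cX_0).
\end{equation}

For $\gamma'$ near $\gamma$, define a background metric $g^{\gamma'}$ by multiplying $e^\theta$ by $1+(\gamma/\gamma'-1)\psi_0(r)$. Here $\psi_0=1$ for $r\leq a/2$ and $\psi_0=0$ near $a$. We identify tensors having the same components in the orthonormal frames of $g$ and $g^{\gamma'}$. For $r\le a/2$, the connection $\n'$ of $g^{\gamma'}$ is given by \eqref{conn} with $\gamma'$ in place of $\gamma$.

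The components with $\gamma_i=1$ require one more term. Let $\cK$ be the space of real, tangential, trace-free symmetric tensors on $\cN$ over these components, of class $H^{s+\mu}$ and with frequencies $k=\pm1$ only. Fix a cutoff $\chi$ equal to $1$ on $[0,a/4]$ and supported in $[0,a/2)$, and put
\[T=T_{\gamma'}K=r\,(r\Lambda)^{\gamma'-1}\chi(r\Lambda)K\qquad(K\in\cK).\]
For small $x=(h,K)\in\cX:=\cX_0\oplus\cK$, view symmetric tensors as endomorphisms by means of $g^{\gamma'}$ and set
\begin{equation}\label{chart}
G(\gamma',x)=A(1+T)A,\qquad A=(1+h)^{1/2}.
\end{equation}
This is our space of cone metrics near $g$. Proposition \ref{asym} shows that $G(\gamma',x)$ has the form \eqref{cone} with $\alpha_i'=2\pi/\gamma_i'$. If all $\alpha_i<2\pi$, then $\cK=0$ and $G=g^{\gamma'}+h$.

\section{$L^2$ analysis on cone-manifolds}\label{weak}

Let $H^1$ be the space of tensors with $u,\n u\in L^2$. Truncation and a logarithmic cutoff show that $C_c^\infty(M^\circ)$ is dense in it. The operator $L:H^1\to(H^1)^*$ is an isomorphism, and
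\begin{equation}\label{korn}
2\|\delta^*V\|^2=\|\n V\|^2+\|\delta V\|^2+(n-1)\|V\|^2\qquad(V\in H^1).
\end{equation}
For $\sigma>0$ and $u\in C_c^\infty(M^\circ)$ we have Hardy's inequality $\|r^{\sigma-1}u\|\lesssim\|r^\sigma\n u\|+\|r^\sigma u\|$.

\subsection{Expansions on a block}

For a function of $\rho$ with values in a block, put
\[[v]_\sigma=\sum_{j\le2}\|\rho^{-\sigma}(\rho\p_\rho)^jv\|_{L^2((0,1),d\rho/\rho)}.\]
If this is finite, then $|v|+|\rho\p_\rho v|=o(\rho^\sigma)$.

\begin{Lem}\label{ode}
Let $D$ be $L$ or $P$. Let $v$ take values in a block, with $v,\,r^{-\mu}Dv\in L^2$ on $\{\rho<2\}$. Then $v=v_0+v_1$, where $v_0$ is a sum of terms $\rho^{\pm(t+S)}c$ with exponents in $(\mu-1,1+\mu)$, and of terms $(\log\rho)c$ with $t+S=0$, each $c$ having a definite spin. Moreover
\[\sum|c|+[v_1]_{1+\mu}\le C_t\big(\lambda\|v\|_{\rho<2}+\lambda^{-1-\mu}\|r^{-\mu}Dv\|_{\rho<2}\big),\]
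with $C_t$ independent of $\lambda$.
\end{Lem}

\begin{proof}
By \eqref{conn},
\begin{equation}\label{indic}
r^2D=I+\rho^2(R_1\rho\p_\rho+R_0),\qquad I=-(\rho\p_\rho)^2+(t+S)^2,
\end{equation}
where $R_0,R_1$ and their $\rho\p_\rho$-derivatives are bounded on $\rho\le2$, uniformly in $\lambda$. Up to constants, the two terms on the right of the claimed estimate are the norms of $\rho v$ and $\rho^{-1-\mu}r^2Dv$ in $L^2(d\rho/\rho)$. Interior estimates bound $[v]_{-1}$ by their sum.

On each spin, $I$ is a scalar operator with constant coefficients in $\log\rho$. So if $\sigma\ne\pm(t+S)$ and $\rho^{-\sigma}Iv\in L^2(d\rho/\rho)$, then $v$ is an element of $\ker I$ plus a remainder with $[\,\cdot\,]_\sigma$ finite, with the corresponding bounds. Apply this first with $\sigma=\mu-1$. Exponents $\le-1$ are excluded because $v\in L^2$, so \eqref{mu} gives a bound for $[v]_{\mu-1}$. By \eqref{indic} we may then take $\sigma=1+\mu$.
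\end{proof}

\subsection{The normalization equation}

Let $H^1_\mu$ be the completion of $C_c^\infty(M^\circ)$ for the norm $\|r^\mu\zeta\|+\|r^\mu\n\zeta\|$. Let $H^1_{-\mu}=\{V:r^{-\mu}V,\ r^{-\mu}\n V\in L^2\}$. For angles smaller than $2\pi$, part (b) of the next lemma is due to Montcouquiol \cite{Mon}.

\begin{Lem}\label{Llem}
\emph{(a)} For $\mu$ small, $L:H^1_{-\mu}\to(H^1_\mu)^*$ is an isomorphism.

\emph{(b)} If $X\in H^1$ and $LX\in C_c^\infty(M^\circ)$, then $dX\in H^1$ and $\delta X\in H^1$.
\end{Lem}

\begin{proof}
(a) An element of $(H^1_\mu)^*$ has the form $\n^*F+F_0$ with $r^{-\mu}F,r^{-\mu}F_0\in L^2$, and it has a unique preimage $V\in H^1$. We must show that $r^{-\mu}\n V\in L^2$. After a cutoff we may assume that $V$ is supported in a thin tube.

If $\gamma=1$, the metric is smooth and the equation holds across $\Sigma$. We then use a parametrix and the fact that pseudodifferential operators of order $0$ are locally bounded on $L^2(w)$ for every Muckenhoupt weight $w\in A_2$ \cite[Chapters V and VI]{Ste}; here $w=r^{-2\mu}$. The same argument handles the $\theta$-invariant part of $V$ for any $\gamma$, since \eqref{conn} then does not involve $\gamma$.

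If $\gamma>1$ and $V$ has zero $\theta$-average, then $|t+S\cosh r|\geq\gamma-\cosh r$. Hence $\|V\|\le Cr\|\n V\|$ on each level set of $r$. Test the equation against $(r+\eta)^{-2\mu}V$. The term coming from the derivative of the weight is at most $C\mu\|(r+\eta)^{-\mu}\n V\|^2$, and is absorbed for small $\mu$. Let $\eta\to0$.

(b) Apply Lemma \ref{ode} to a block of $X$. Logarithms and negative exponents are excluded because $X\in H^1$. The remaining terms have bounded covariant derivative, except for $\rho^{t-1}c\,\e$ with $t>1$. But $\n_0$ of this term is a multiple of $\e\otimes\e$, which is symmetric. So every block of $dX$ is bounded.

Near $\Sigma$, the form $dX$ solves an equation $(\n^*\n+\text{const})\,dX=0$. For a bounded solution, a logarithmic cutoff gives the Caccioppoli inequality $\|\psi\n dX\|\le C\|dX\|_{L^2(U)}$. Here $\psi$ is a fixed radial cutoff equal to $1$ near $\Sigma$, and $C$ does not depend on the block. Summing over blocks gives $dX\in H^1$. Finally, $d\delta X=LX-2(n-1)X-\delta dX\in L^2$.
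\end{proof}

\subsection{Weak solutions}

The Friedrichs extension of $P$ is not compatible with the Bianchi gauge when an angle exceeds $\pi$. We use instead an extension suggested by \eqref{koiso}; compare \cite{MM}.

\begin{Prop}\label{weaksol}
For every symmetric $f\in L^2$ there is a symmetric $u\in L^2$ with $Pu=f$ on $M^\circ$, $d^\n u\in L^2$ and $Bu\in H^1$.
\end{Prop}

\begin{proof}
Let $\mathcal D$ be the closure of the compactly supported smooth $2$-tensors for the graph norm of $d^\n$. It contains $H^1$. It also contains $\n H^1$, because $d^\n\n$ is a curvature term. Let $\mathcal H$ be the space of symmetric $u\in\mathcal D$ with $\delta u\in L^2$. It is a Hilbert space for the scalar product
\[Q(u,u')=\la d^\n u,d^\n u'\ra+\la\delta u,\delta u'\ra+(n-2)\la u,u'\ra+\la\tr u,\tr u'\ra.\]
Define $u\in\mathcal H$ by $Q(u,\cdot)=\la f,\cdot\ra$. Then $Pu=f$ by \eqref{koiso}.

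Let $\phi\in C_c^\infty(M^\circ)$ and $X=L^{-1}\phi\in H^1$. Put $u'=B^tX=\n X-\frac12dX+\frac12(\delta X)g$. By Lemma \ref{Llem}(b), $u'\in\mathcal D$. Both $\delta u'=\frac12\phi$ and $Pu'=B^t\phi$ have compact support. So $u'\in\mathcal H$ and $\delta^\n d^\n u'\in L^2$, and we may integrate by parts:
\[\la f,B^tX\ra=Q(u,u')=\la u,B^t\phi\ra.\]
Let $V\in H^1$ be the solution of $\la LV,\zeta\ra=\la f,B^t\zeta\ra$ for all $\zeta\in H^1$. The left side above equals $\la V,\phi\ra$. Hence $Bu=V$.
\end{proof}

\section{Study of the linearized operator}\label{linear}

\begin{Thm}\label{onto}
Every symmetric $f\in\cY$ can be written $f=E'(h+T_\gamma K)+\delta^*V$ with $(h,K)\in\cX$ and $V\in H^1$.
\end{Thm}

Since $\cY\subset L^2$, Proposition \ref{weaksol} gives $u$ with $f=Pu=2E'u+2\delta^*Bu$. As $E'\delta^*=0$, it suffices to prove that
\begin{equation}\label{goal}
u=h+T_\gamma K+\delta^*X\qquad\text{with }(h,K)\in\cX,\ X\in L^2.
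\end{equation}
By interior regularity, $u\in H^{s+2}_{\rm loc}(M^\circ)$. After multiplying by a radial cutoff we may assume that $u$ is supported in $U$. We still have $Pu\in\cY$, $d^\n u\in L^2$ and $Bu\in H^1$.

Let $v$ be the component of $u$ in a block with $t\geq0$, and put $F=Pv$. We prove \eqref{goal} for $v$, with bounds that can be summed. For any $w$ in a block, supported in $U$, we have
\begin{equation}\label{ell}
\|w\|_{\cX_0}\lesssim\|r^{-2}w\|_\cY+\|r^{-1}\n w\|_\cY+\|\n^2w\|_\cY\lesssim\|Pw\|_\cY+(\lambda+|k|)^s\|r^{-2-\mu}w\|,
\end{equation}
uniformly in the block. To see this, apply the interior estimate of order $j+2$ on balls of radius comparable to $r$, multiply by $(\lambda+|k|)^{s-j}$, and sum over $j\le s$.

\subsection{Behaviour near the singular locus}

Let $\nu$ be the endomorphism equal to $t+S$ on the spins where $t+S>-1$, and to $|t+S|$ on the others. The others are $S=-1,-2$ when $t=0$, and $S=-2$ when $t=1$.

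\begin{Lem}\label{expan}
The expansion of $v$ given by Lemma \ref{ode} contains only terms $\rho^\nu c$.
\end{Lem}

\begin{proof}
For $t=0$, the only other possible term is $(\log\rho)c$ with $c$ of spin $0$. It would give $d^\n v=r^{-1}e^r\wedge c$ modulo $L^2$. Since $d^\n v\in L^2$, we get $e^r\wedge c=0$. For a symmetric tensor of spin $0$ this forces $c=0$.

For $t\ge1$, the other possible terms are the following, with $b$ a tangential $1$-form and $c$ a function:
\[r^{1-t}\e\odot b\quad(\log r\ \e\odot b\text{ if }t=1),\qquad r^{2-t}c\,\e^2\text{ with }t>1\quad(\log r\ c\,\e^2\text{ if }t=2).\]
By Hardy's inequality, $r^{\sigma-1}Bv\in L^2$ for all $\sigma>0$. So the leading term of $Bv$ cannot be a negative power of $r$. Let $B_0$ be the Bianchi operator formed with $\n_0$. For $\varphi=\varphi(r)$, \eqref{flat} gives
\[B_0(\varphi\,\e\odot b)=-\tfrac12\Big(\varphi'-\frac{t-1}r\varphi\Big)b,\qquad B_0(\varphi c\,\e^2)=-\Big(\varphi'-\frac{t-2}r\varphi\Big)c\,\e.\]
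The first unwanted term therefore contributes a nonzero multiple of $r^{-t}b$ to $Bv$. This is more singular than every other contribution, so $b=0$.

The second contributes a nonzero multiple of $r^{1-t}c\,\e$. Now $B_0$ kills the terms $\rho^\nu c$ when $t>1$. Also $B-B_0$ is $O(r)$ on multiples of $\e^2$, which are trace-free and have no tangential index. So the rest of $Bv$ is $O(1+r^{3-t}|\log r|)$, and $c=0$.
\end{proof}

\subsection{Uniform estimates}

\emph{High frequencies.} If $t\ge4$, then $v_0=0$ in Lemma \ref{ode}. We may therefore pair $Pv=F$ with $r^{-2-2\mu}v$ and integrate by parts without boundary term. With $\xi=\|r^{-1-\mu}\n v\|$ and $\eta=\|r^{-2-\mu}v\|$, this gives
\[\xi^2\le2(1+\mu)\xi\eta+C\eta^2+\|r^{-\mu}F\|\,\eta.\]
By \eqref{conn}, $\xi\geq C^{-1}(t-4)\eta$. So there is $t_0$ such that $\eta\lesssim\|r^{-\mu}F\|$ for $t\ge t_0$. Then \eqref{ell} gives $\|v\|_{\cX_0}\lesssim\|F\|_\cY$, uniformly in these blocks.

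\medskip
\emph{Low frequencies.} From now on $t<t_0$, which leaves finitely many values of $t$. Put $D_\nu=\p_r-\nu/r$. By \eqref{conn},
\[P=D_\nu^*D_\nu+\frac{\lambda^2}{\cosh^2r}+R,\qquad\|R(r)\|\le C\lambda,\]
where $R$ contains no $r$-derivative and the adjoint is taken for the volume form of $g$. By Lemma \ref{expan}, $D_\nu v=O(r^\mu)$ and $v=O(r^{\mu-1})$. So the boundary term $r|D_\nu v||v|$ tends to $0$.

Pair the equation with $\varpi^2v$, where $\varpi=(r+1/\lambda)^{-\mu}$. Since $|\varpi'|\le\mu\lambda\varpi$,
\[\|\varpi D_\nu v\|^2+\frac{\lambda^2\|\varpi v\|^2}{\cosh^2a}\le2\mu\lambda\|\varpi D_\nu v\|\|\varpi v\|+C\lambda\|\varpi v\|^2+\|\varpi F\|\|\varpi v\|.\]
As $\mu<\frac14$ and $a\le1$, the first two terms on the right are absorbed when $\lambda$ exceeds some $\lambda_0$. Put $N=\|r^{-\mu}F\|$, and add $\|v\|$ to $N$ for the finitely many blocks with $\lambda\le\lambda_0$. In all cases
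\begin{equation}\label{energy}
\lambda^2\|\varpi v\|\lesssim N,\qquad\sum_{\text{low blocks}}\lambda^{2s}N^2<\infty.
\end{equation}

Put $N_0=\lambda^{-1-\mu}N$. Lemmas \ref{ode} and \ref{expan} and \eqref{energy} give $v_0=\sum\rho^\nu c$ with $\sum|c|+[v_1]_{1+\mu}\lesssim N_0$. Let $w=v-\chi(\rho)v_0$. Using this bound for $\rho\le1$ and \eqref{energy} for $\rho\geq1$, we get $\|r^{-2-\mu}w\|\lesssim N$.

By \eqref{indic}, $P(\chi v_0)$ is a sum of terms $O(\lambda^2\rho^\nu N_0)$ supported in $\rho\le1$, and so are its $\rho\p_\rho$-derivatives. Since $\nu>\mu-1$, its $\cY$ norm is $O(\lambda^sN)$. Thus \eqref{ell} gives
\begin{equation}\label{rem}
\|v-\chi v_0\|_{\cX_0}\lesssim\|F\|_\cY+\lambda^sN.
\end{equation}

\subsection{Removal of the singular terms}

It remains to treat $\chi v_0$. Call a tensor in the block \emph{negligible} if it is supported in $\rho\leq a/2$ and is $O(\rho^\sigma N_0)$ with all its $\rho\p_\rho$-derivatives, for some $\sigma>1+\mu$ depending only on $t$. Its $\cX_0$ norm is then $O(\lambda^sN)$. We write $\equiv$ for equality modulo negligible tensors. Terms containing a derivative of $\chi$ will always be negligible.

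\medskip
\emph{Case $t=0$.} Here $v_0=c+\rho c'$, with $c$ of spin $0$ and $c'$ a sum of tensors of spins $\pm1$. By \eqref{flat}, $\n_0c=0$ and $\n_0^2(\rho c')=0$, and \eqref{conn} gives $\n^2(\chi v_0)=O(\lambda^2N_0)$, with all $\rho\p_\rho$-derivatives. As $\p_\theta v_0=0$, we get $\|\chi v_0\|_{\cX_0}\lesssim\lambda^sN$.

\medskip
\emph{Case $t>1$.} Here $v_0=\rho^{t-2}c\,\e^2+\rho^{t-1}\e\odot b$, where either term may be absent. Put
\[X=\frac\chi\lambda\Big(\frac{\rho^{t-1}}{t-1}c\,\e+\frac{\rho^t}tb'\Big),\qquad b'=b-\frac{d_\Sigma c}{(t-1)\lambda}.\]
By \eqref{flat}, $\delta^*X=\chi v_0+O(\rho^tN_0)$. Since $t>1+\mu$, this says that $\chi v_0\equiv\delta^*X$.

\medskip
\emph{Case $t=1$.} This occurs only when $\gamma=1$. Here $v_0=\e\odot b+\rho(K_1+c\,g_C+c'\e^2)$ with $K_1$ tangential. By \eqref{flat},
\begin{gather*}
\delta^*(\lambda^{-1}\chi\rho\,b)\equiv\chi(\e\odot b+\rho\lambda^{-1}\delta_\Sigma^*b),\\
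\delta^*(\lambda^{-1}\chi\rho^2c\,\bar\e)\equiv2\chi\rho c\,g_C,\qquad
\delta^*(\lambda^{-1}\chi\rho^2c'\e)\equiv\chi\rho c'(\e^2+g_C).
\end{gather*}
Modulo trivial deformations we are left with $\chi\rho K_2$, where $K_2$ is tangential and $|K_2|\lesssim N_0$.

For a function $\varphi$ in the block, let $X_\varphi$ be the $1$-form with components
\[X_\varphi=\varphi\,(e^r+i\cosh r\,e^\theta)-\sinh r\,d_\Sigma\varphi.\]
It describes a normal displacement of $\Sigma$. From \eqref{conn}, with $\varphi_j=\n_j^\Sigma\varphi$,
\begin{gather*}
\n_{e_r}X_\varphi=i\sinh r\,\varphi e^\theta-\cosh r\,d_\Sigma\varphi,\qquad\n_{e_\theta}X_\varphi=-i\sinh r\,\varphi e^r-i\,d_\Sigma\varphi,\\
\n_{e_j}X_\varphi=\varphi_j(\cosh r\,e^r+ie^\theta)+\tanh r\,(\varphi e^j-\n^\Sigma_jd_\Sigma\varphi).
\end{gather*}
So $\delta^*X_\varphi=\tanh r\,(\varphi g_\Sigma-\n^\Sigma d_\Sigma\varphi)$, whose trace is $\tanh r\,(m+\Delta_\Sigma)\varphi$. The Jacobi operator $m+\Delta_\Sigma$ is positive and comparable to $\lambda^2$. Solve $(m+\Delta_\Sigma)\varphi=\lambda\tr K_2$, so that $|\varphi|\lesssim N_0/\lambda$. Then
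\[\chi\rho K_2-\delta^*(\chi X_\varphi)\equiv\chi\rho K_3=T_1(\lambda K_3),\]
where $K_3$ is tangential and trace-free, and $\|\lambda K_3\|_{H^{s+\mu}}\lesssim\lambda^{s+\mu+1}N_0=\lambda^sN$.

\medskip
In each case the $1$-forms we used have $L^2$ norm $O(N)$. By \eqref{energy}, \eqref{rem} and the high frequency estimate, the sums over all blocks converge in $\cX_0$, in $\cK$ and in $L^2$. Taking real parts gives \eqref{goal} and proves Theorem \ref{onto}. \qed

\section{Einstein deformations}\label{nonlinear}

\subsection{The nonlinear operator}

\begin{Lem}\label{analytic}
The map $(\gamma',x)\mapsto E(G(\gamma',x))$ is real-analytic from a neighbourhood of $(\gamma,0)$ in $\mathbb R^p\times\cX$ to $\cY$.
\end{Lem}

\begin{proof}
Only the region $r\leq a/2$ needs discussion. There
\[\n'=\n+(\gamma'-\gamma)\,\frac{e^\theta\otimes\p_\theta}{\sinh r}.\]
By \eqref{alg} and the definition of $\cX_0$, the tensors $h,\n'h\in\cA$ and $\n'^2h\in\cY$ depend analytically on $(\gamma',h)$. The same then holds with $A$ in place of $h$.

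On a block with $k=1$ we have $T=\lambda^{-1}\rho^{\gamma'}\chi(\rho)K$, and \eqref{flat} applies to $\n'$ with $t=\gamma'$. It gives
\[\n'T=O(\rho^{\gamma'-1}|K|),\qquad\n'^2T=\gamma'(\gamma'-1)r^{-2}\e\otimes\e\otimes T+O(\lambda\rho^{\gamma'-1}|K|),\]
with all $\rho\p_\rho$-derivatives, and the conjugate formulas for $k=-1$. Let $\Theta$ be the sum over all blocks of the leading terms of $\n'^2T$. For $|\gamma'-1|<\frac14$ we obtain
\begin{equation}\label{T}
T\in r^{3/4}\bH^s,\qquad\n'T\in r^{-1/4}\bH^s,\qquad\Theta\in r^{-5/4}\bH^s,\qquad\n'^2T-\Theta\in\cY.
\end{equation}
These bounds hold locally uniformly for complex $\gamma'$, so the dependence on $\gamma'$ is analytic.

It follows that $G^{\pm1}\in\cA$, $\n'G\in r^{-1/4}\bH^s$ and $\n'^2G-A\Theta A\in\cY$, analytically. Now
\[\Ric(G)=\Ric(g^{\gamma'})+\sigma_G(\n'^2G)+G^{-1}*G^{-1}*\n'G*\n'G,\]
where
\[\sigma_G(W)_{ij}=\tfrac12G^{kl}(W_{kijl}+W_{kjil}-W_{klij}-W_{ijkl}).\]
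Since $r^{-1/2}\bH^s\subset\cY$, only $\sigma_G(A\Theta A)$ remains to be considered.

Let $h_0$ be the spin $0$ part of $h$, and let $A_0=(1+h_0)^{1/2}$. By \eqref{alg}, $A-A_0\in r\cA$. So by \eqref{T}, replacing $A$ by $A_0$ and $G$ by $A_0^2$ changes $\sigma_G(A\Theta A)$ by an analytic term in $r^{-1/2}\bH^s$. The endomorphism $A_0$ is block diagonal and scalar on the normal plane. The tensor $\Theta$ is normal and trace-free in its first two indices, and tangential and trace-free in its last two. Hence each of the four terms of $\sigma_{A_0^2}(A_0\Theta A_0)$ vanishes.
\end{proof}

For $G=G(\gamma',x)$, define $\mathbf B_G:r^\mu L^2\to(H^1_\mu)^*$ by
\[\la\mathbf B_Gf,\zeta\ra=\int G(f,B^t_G\zeta)\,dv_G.\]
Thus $\mathbf B_Gf=0$ if and only if $B_Gf=0$ on $M^\circ$. By Hardy's inequality, the $H^1_\mu$ norm controls $\|r^{\mu-1}\zeta\|$, and therefore also $\|r^{\mu-1}\p_\theta\zeta\|$. Together with $\n'G\in r^{-1/4}\bH^s$, this shows that $\mathbf B_G$ is continuous in $(\gamma',x)$ for the operator norm. With $\delta^*$ still that of $g$, we have $\mathbf B_g\delta^*=\frac12L$. By Lemma \ref{Llem}(a),
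\begin{equation}\label{iso}
\mathbf B_G\,\delta^*:H^1_{-\mu}\longrightarrow(H^1_\mu)^*\ \text{ is an isomorphism for $(\gamma',x)$ near $(\gamma,0)$.}
\end{equation}

\subsection{Construction of Einstein deformations changing the angles}

Let $\cY_1=\cY\cap\delta^*H^1$. By \eqref{korn} it is a closed subspace of the symmetric tensors in $\cY$. If $V\in H^1$ and $\delta^*V\in\cY_1$, then $LV=2B\delta^*V\in(H^1_\mu)^*$, so $V\in H^1_{-\mu}$.

\begin{Thm}\label{exist}
There is a neighbourhood $\cU$ of $(\gamma,0)$ in $\mathbb R^p\times\cX$ in which the solutions of $E(G(\gamma',x))=0$ form a real-analytic submanifold. This submanifold is the product of a ball in the variable $\gamma'$ with a ball in a Hilbert space. In particular there is an analytic family of Einstein cone metrics $g_{\alpha'}$ with angles $\alpha'$ and $g_\alpha=g$.
\end{Thm}

\begin{proof}
Let $\Phi(\gamma',x)$ be the class of $E(G(\gamma',x))$ modulo $\cY_1$. By Lemma \ref{analytic}, $\Phi$ is analytic. Its differential in $x$ at $(\gamma,0)$ sends $(h,K)$ to the class of $E'(h+T_\gamma K)$, and is onto by Theorem \ref{onto}. The implicit function theorem in Hilbert spaces gives the stated description for $\Phi^{-1}(0)$.

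If $\Phi(\gamma',x)=0$, then $E(G)=\delta^*V$ with $V\in H^1_{-\mu}$. The contracted Bianchi identity $B_GE(G)=0$ gives $\mathbf B_G\delta^*V=0$. By \eqref{iso}, $V=0$, so $G$ is Einstein. Its angles are identified in Proposition \ref{asym}.
\end{proof}

We shrink $\cU$, keeping the product structure, so that \eqref{iso} and the surjectivity of $D_x\Phi$ hold throughout $\cU$, and so that $|\gamma'_i-\gamma_i|<\frac14$.

\subsection{Local rigidity}

\begin{Thm}\label{rigid}
Two Einstein metrics in $\cU$ with the same $\gamma'$ are isometric. The isometry is isotopic to the identity and preserves each $\Sigma_i$ with $\gamma_i'\ne1$.
\end{Thm}

\begin{proof}
By Theorem \ref{exist}, the two metrics are joined by a smooth path $G_\tau=G(\gamma',x_\tau)$ of Einstein metrics, $0\le\tau\le1$. Write $G=G_\tau$ and $\dot G=\p_\tau G_\tau$, so that $E'_G\dot G=0$. All bounds below are uniform in $\tau$.

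\emph{The variation is trivial.} Put $\ell(f)=\int G(f,\overline{\dot G})\,dv_G$, where the bar is now taken with respect to $G$. Any tensor $W$ in the image of $D_xG$ is bounded and satisfies $\n^GW=O(r^{-1/4})$. Since $G$ is Einstein, the operator $W\mapsto\overline{E'_GW}$ is formally self-adjoint. The boundary terms in Green's formula on $\{r=\eta\}$ are $O(\eta^{3/4})$. Hence $\ell(E'_GW)=0$.

By \eqref{iso} there is a unique $Z\in H^1_\mu$, continuous in $\tau$, such that
\[\la\mathbf B_G\delta^*V,Z\ra=\ell(\delta^*V)\qquad\text{for all }V\in H^1_{-\mu}.\]
Every symmetric $f\in\cY$ has the form $E'_GW+\delta^*V$ with $V\in H^1_{-\mu}$, because $D_x\Phi$ is onto. Also $\mathbf B_GE'_GW=0$ by the Bianchi identity. So $\ell(f)=\la\mathbf B_Gf,Z\ra$ for all such $f$. This means that $\overline{\dot G}=B_G^tZ$, that is, $\dot G=\delta_G^*Z$.

\emph{The field $Z$ near $\Sigma$.} Differentiating this equation and permuting indices gives
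\begin{equation}\label{prol}
(\n^G)^2Z=\n^G\dot G*1+\mathrm{Rm}(G)*Z.
\end{equation}
So $Z$ is continuous in $\tau$ with values in $C^2_{\rm loc}(M^\circ)$. By \eqref{T}, $\mathrm{Rm}(G)=O(r^{-5/4})$. Integrate \eqref{prol} twice along radial lines, starting from a small fixed radius. Since $r\cdot r^{-5/4}$ is integrable, we find that $Z$ is bounded. It follows that $\n^GZ$, and hence $\n'Z$, is $O(r^{-1/4})$.

Suppose that $\gamma'\ne1$. By \eqref{conn}, $(\gamma'\p_\theta+\cosh r\,J)Z=O(r^{3/4})$ on each circle. As $1\notin\gamma'\mathbb Z$, this operator is uniformly invertible on the normal components for small $r$. Hence $Z(\p_r)\to0$ as $r\to0$. Next,
\[\p_r\big(Z(\p_r)\big)=\dot G(\p_r,\p_r)+Z(\n^G_{\p_r}\p_r).\]
The vector $\n^G_{\p_r}\p_r$ is bounded. Indeed, it involves only components of $\n'G$ with $\p_r$ in one of the last two slots, while $T$ is tangential and $A\p_r$ is a multiple of $\p_r$ up to $O(r)$. Therefore $Z(\p_r)=O(r)$. Since $G(\p_r,\cdot)$ is a positive multiple of $dr$ up to $O(r)$, the $G$-dual vector field $Z^\sharp$ satisfies $|dr(Z^\sharp)|\le Cr$. Its trajectories cannot reach this component of $\Sigma$ in finite time, in either direction.

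Suppose that $\gamma'=1$. Then $g^{\gamma'}$ is smooth across this component and $\Theta=0$. So $\n'^2G$ and $\n'^2\dot G$ are $O(r^{\mu-1})$, and by \eqref{prol} so is $(\n^G)^2Z$. Thus $G$, $\dot G$ and $Z^\sharp$ extend across the component with class $C^{1,\mu}$.

\emph{Conclusion.} The flow $\phi_\tau$ of $-\frac12Z^\sharp_\tau$ is defined for $0\le\tau\le1$ on the complement of the components with $\gamma'_i\neq1$. It consists of $C^1$ diffeomorphisms, and
\[\p_\tau(\phi_\tau^*G_\tau)=\phi_\tau^*(\dot G-\delta_G^*Z)=0.\]
These isometries extend to the metric completions, and the extensions form the required isotopy.
\end{proof}

\section{Behaviour of the deformations}

It remains to check that the metrics \eqref{chart} have the announced singularities.

\begin{Prop}\label{asym}
The metric $G(\gamma',x)$ has the form \eqref{cone} with $\alpha'_i=2\pi/\gamma'_i$.
\end{Prop}

\begin{proof}
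By Sobolev embedding, the following estimates hold together with three derivatives $r\p_r,\p_\theta,\n^\Sigma$. First, $T=O(r^{\gamma'})$. Second, $h$ differs from its $\theta$-average by $O(r^{1+\mu})$. Third, since $\p_r^2h\in\cY$, this average is $h_0+rh_1+O(r^{1+\mu})$, with $h_0$ and $h_1$ of class $H^s$ on $\Sigma$.

By \eqref{alg}, $Jh_0=0$. By \eqref{conn}, the $(e_\theta,e_\theta)$ component of the Hessian of the average is $r^{-1}(J^2+1)h_1+O(r^{\mu-1})$. As it lies in $\cY$, we get $J^2h_1=-h_1$. So $h_1$ has only spins $\pm1$, and
\[G=e^{2u}(dr^2+\gamma'^{-2}r^2d\theta^2)+\hat g+2r\,dr\odot b+2r^2d\theta\odot b'+O(r^\kappa),\]
where $u,\hat g,b,b'$ are defined on $\Sigma$. Take $e^ur$ as the new radial coordinate. This removes the factor $e^{2u}$ and changes only $b$ and $b'$, up to $O(r^2)$. The horizontal displacement $y\mapsto y-\frac12r^2\hat g^{-1}b$ along $\Sigma$ then removes the term in $b$. Completing the square in $d\theta$ gives \eqref{cone}.
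\end{proof}

\medskip

We end with two questions that these results leave open. The first is whether the family $g_{\alpha'}$ can be continued far from $\alpha$. Starting from a smooth hyperbolic manifold and reaching the angle $2\pi/d$ would give Einstein metrics on its $d$-fold branched covers, as conjectured in \cite{Ham}. Theorem \ref{exist} starts this path, but gives no control on its length. The second concerns angles well above $2\pi$. In dimension $3$, local rigidity holds for all angles if the tube is wide enough \cite{HK2}, and infinitesimal rigidity fails in general \cite{Izm}. We do not know whether a flexible example exists when $n\ge4$.

\end{document}
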